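\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bX}{\bar X}
\newcommand{\bV}{\bar V}
\newcommand{\bZ}{\bar Z}
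\newcommand{\bF}{\bar F}
\newcommand{\eps}{\varepsilon}
\newcommand{\err}{\mathfrak{e}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Mean-Field Derivation of the Vlasov--Stokes System]{Mean-Field Derivation of the Vlasov--Stokes System from Inertial Particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ rigid inertial particles that interact through a Stokes fluid with no-slip boundary conditions, in the scaling where the total drag is of order one. The expected limit is the Vlasov--Stokes system. The earlier derivations known to us require either vanishing inertia or a single velocity at each point. We remove both restrictions, on arbitrary time intervals and for arbitrary coupling strength. In two dimensions we prove propagation of chaos from independent initial data, with rate $\sqrt{\log N/N}$ for every trajectory. In three dimensions we prove the limit for initial configurations that satisfy explicit conditions, and we construct such configurations for every compactly supported Lipschitz density.

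The proof treats the hydrodynamic force as an alignment force and adapts a monotone coupling argument from the theory of flocking.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
A spray or a suspension consists of many small bodies that feel one another through the surrounding fluid. Its standard continuum description couples a Vlasov equation for the bodies to a fluid equation by a drag force, see \cite{Ham,JP}. Deriving this description from Newton's laws for the individual bodies is a long-standing problem. The force on a body is not a sum over pairs: it comes from a boundary value problem involving all the bodies, and it blows up near contact. Moreover, in a kinetic regime streams with different velocities cross, so close approaches keep occurring.

The static part of the problem, with prescribed positions and velocities, is well understood and leads to the Brinkman equation \cite{All,DGR,Hil,CH}. For particles without inertia, the dynamical limit was obtained by H\"ofer \cite{Hof1} and Mecherbet \cite{Mec}. With inertia, H\"ofer and Schubert \cite{HS1,HS2} reached the Vlasov--Stokes system perturbatively, in a regime where the inertia vanishes as $N\to\infty$. The closest result we know is due to H\"ofer, Mecherbet and Schubert \cite{HMS}. It keeps the inertia of order one, but it treats monokinetic data, whose velocities are given by a Lipschitz field, for times of the order of the inverse Lipschitz constant. Other derivations replace the bodies by points with a mollified drag \cite{FLR}. The recent progress on singular mean-field limits in \cite{DJ,FW} concerns pair forces.
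\medskip

In this paper the particles are balls $B_i=B(X_i,R)$ of mass $1/N$ in the torus $\T^d=\R^d/\mathbb Z^d$, $d\in\{2,3\}$. They translate according to
\begin{equation}\label{micro}
\begin{cases}
\dot X_i=V_i,\qquad \dfrac1N\dot V_i=\displaystyle\int_{\partial B_i}\big(\nabla u^N+(\nabla u^N)^T-p^NI\big)\mathbf n\dd S,\\[3mm]
-\Delta u^N+\nabla p^N=0,\quad\nabla\cdot u^N=0\quad\text{in }\T^d\setminus\bigcup_i\overline{B_i},\\[1mm]
u^N=V_i\quad\text{in }\overline{B_i},
\end{cases}
\end{equation}
where $\mathbf n$ is the outer normal of $B_i$. We fix any $\kappa>0$ and take the critical radius of homogenization theory \cite{All},
\begin{equation}\label{radius}
R=e^{-4\pi N/\kappa}\quad(d=2),\qquad R=\frac{\kappa}{6\pi N}\quad(d=3).
\end{equation}
The expected limit is the \emph{Vlasov--Stokes system}
\begin{equation}\label{VS}
\begin{cases}
\partial_tf+v\cdot\nabla_xf+\kappa\nabla_v\cdot\big((u-v)f\big)=0,\\[1mm]
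-\Delta u+\nabla p=J:=\kappa\displaystyle\int_{\R^d}(v-u)f\dd v,\qquad\nabla\cdot u=0.
\end{cases}
\end{equation}
We derive \eqref{VS} from \eqref{micro} for general kinetic data and on every finite time interval. There is no cut-off, noise or smallness assumption. For $d=2$ the result holds for independent initial data (Theorem~\ref{thm:2D}). For $d=3$ it holds for suitably prepared configurations, which exist for every initial density that we consider (Theorems~\ref{thm:3D} and~\ref{thm:exist}). We do not settle the case of independent data in three dimensions.
\medskip

Our starting point is the analysis of nonlinear flocking by Nguyen, Shvydkoy and Tan \cite{NST}, which builds on \cite{NS}. They run the particles and the limiting characteristics from the same data and split the difference of the forces into three parts, caused by the velocity error, the displacement and the sampling. The first part has a sign by monotonicity. The other two lead to paired inequalities of the form $a'\le b$, $b'\le Ca+\text{source}$ for the position and velocity errors. This scheme fits \eqref{micro} because the Stokes force is itself an alignment force. It equals $-\sA(X)V$, where $\sA(X)$ is symmetric, nonnegative and annihilates common translations.

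The scheme gives mean-square estimates, whereas a single near contact can ruin any approximation of $\sA$. We therefore add three ingredients. The first is a pointwise estimate for $\sA$, which turns the paired inequalities into bounds for each particle. The second, for $d=2$, uses these bounds and Liouville's formula to dominate the $N$-particle density by a product, and then uses the product to exclude close encounters. The third, for $d=3$, is a construction of samples whose trajectories avoid one another by a margin larger than their sampling error.

Several other tools are borrowed. The sign of $\sA$ was used for inertial particles in \cite{HS1,HS2}. Our variational approximation of $\sA^{-1}$ is that of Rotne and Prager \cite{RP}. Maximum-norm comparisons for singular forces appear in \cite{HJ,LP}, and comparisons of the $N$-particle density with a product appear in \cite{JW}. Stratified sampling is classical \cite{Hab}.

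Section~\ref{sec:prelim} collects the auxiliary facts and states the results. Section~\ref{sec:stab} proves the paired inequalities. Sections~\ref{sec:2D} and~\ref{sec:3D} treat two and three dimensions, and Section~\ref{sec:aux} proves the auxiliary statements.

\subsection*{Notations}
On $\T^d$, $|x|$ is the distance to the origin. For $Y,Y'\in(\R^d)^N$ we set
\[
\langle Y,Y'\rangle=\frac1N\sum_iY_i\cdot Y_i',\qquad\|Y\|_2^2=\langle Y,Y\rangle,\qquad\|Y\|_\infty=\max_i|Y_i|,
\]
and likewise for scalar families. We write $\cZ=\{Y:\sum_iY_i=0\}$, and $\Pi$ is the orthogonal projection onto $\cZ$. The Wasserstein-$1$ distance is $\cW_1$. Constants $C,c>0$ may depend on $\kappa$, $T$, $f_0$ and the number $\Lambda$ of Definition~\ref{def:reg}, but not on $N$, which is always taken large.

\section{Preliminaries and Statement of Main Results}\label{sec:prelim}
We first write \eqref{micro} as an alignment system and describe the limit flow. We then state three auxiliary lemmas and the main theorems.

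\subsection{The resistance matrix}
Suppose the closed balls are disjoint. Let $\cH$ be the space of divergence-free fields in $H^1(\T^d)$ that are constant on each $B_i$. The fluid velocity $u^N$ is the minimizer in
\begin{equation}\label{Adef}
\langle V,\sA(X)V\rangle=\min\Big\{\int_{\T^d}|\nabla\psi|^2\dd x:\ \psi\in\cH,\ \psi=V_i\text{ on }B_i\text{ for all }i\Big\}.
\end{equation}
This defines a symmetric nonnegative matrix $\sA$. After an integration by parts, \eqref{micro} reads
\begin{equation}\label{ODE}
\dot X=V,\qquad\dot V=-\sA(X)V.
\end{equation}
The kernel of $\sA$ consists of the vectors $(v,\dots,v)$. We write $\sA^{-1}$ for its inverse on $\cZ$.

The map $X\mapsto\sA(X)$ is smooth. Indeed, nearby configurations are related by volume-preserving diffeomorphisms that translate each ball and depend smoothly on $X$. Pulling back vector fields turns \eqref{Adef} into a smooth family of quadratic forms on a fixed space, coercive modulo constants. Since $\|V\|_2$ is nonincreasing, \eqref{ODE} has a unique solution $Z_i=(X_i,V_i)$ as long as the balls stay apart.

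\subsection{The Stokeslet and the limit flow}
Let $G$ be the periodic Stokeslet. Its Fourier coefficients are $(I-m\otimes m/|m|^2)/(4\pi^2|m|^2)$ for $m\neq0$, and its mean is zero. In $\{|x|<1/2\}$ it differs by a smooth function from the whole-space Stokeslet
\[
G_0(x)=\frac1{4\pi}\Big(-I\log|x|+\frac{x\otimes x}{|x|^2}\Big)\quad(d=2),\qquad
G_0(x)=\frac1{8\pi|x|}\Big(I+\frac{x\otimes x}{|x|^2}\Big)\quad(d=3).
\]
Put
\[
k(r)=\log\frac2r,\quad g(r)=\frac1{4\pi}\Big(\log\frac1r+\frac12\Big)\quad(d=2),\qquad
k(r)=\frac1r,\quad g(r)=\frac1{6\pi r}\quad(d=3).
\]
Then $|G(x)|\le Ck(|x|)$ and $|\nabla G(x)|\le C|x|^{1-d}$. By \eqref{radius}, $g(R)/N=\kappa^{-1}+O(N^{-1})$.

Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Define
\[
\ell=N^{-1/d}\log N,\qquad G_\ell(x)=\chi(|x|/\ell)G(x),\qquad\beta=\frac{d+1}2<d.
\]
The truncation is used only in the estimates. In both dimensions,
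\begin{equation}\label{Gell}
|G_\ell(x)|+|G_\ell(x)|^2+|\nabla G_\ell(x)|\le C(|x|+\ell)^{-\beta}.
\end{equation}

Throughout, $f_0$ is a compactly supported Lipschitz probability density on $\T^d\times\R^d$, and $\cK$ is the closed unit neighborhood of its support. The next statement is the periodic version of a known result, see \cite{Hof2}. A proof is included in Section~\ref{sec:aux}.

\begin{proposition}\label{prop:WP}
System \eqref{VS} has a unique global solution with datum $f_0$ such that, on each bounded time interval, $f$ and $u$ are Lipschitz in all variables and $f$ has compact support.
\end{proposition}

Note that $\int J\dd x=0$ and $u=G*J+\int u\dd x$. Let $\Psi_t(z)=(\bX,\bV)(t,z)$ be the flow of
\[
\dot{\bX}=\bV,\qquad\dot{\bV}=-\bF,\qquad\bF(t,z):=\kappa\big(\bV-u(t,\bX)\big).
\]
It is bi-Lipschitz uniformly in $t\in[0,T]$, its Jacobian is $e^{-d\kappa t}$, and
\begin{equation}\label{transport}
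f_t(\Psi_t(z))=e^{d\kappa t}f_0(z).
\end{equation}
Given initial data $Z_i(0)=z_i$, we write $\bZ_i=(\bX_i,\bV_i)=\Psi_t(z_i)$, $\bF_i=\bF(t,z_i)$ and $\mu_t^N=\frac1N\sum_i\delta_{Z_i(t)}$.

\begin{definition}\label{def:reg}
A configuration $(z_1,\dots,z_N)\in\cK^N$ is \emph{$(\Lambda,\eps)$-regular} if, for all $t\in[0,T]$, $x\in\T^d$ and $r\ge\ell$,
\begin{gather}
\#\{j:|\bX_j(t)-x|\le r\}\le\Lambda Nr^d,\label{D}\\
\Big|\frac1N\sum_jG_\ell(x-\bX_j)\bF_j-(G_\ell*J)(x)\Big|+\Big|\frac1N\sum_j\bF_j\Big|\le\eps.\label{Q}
\end{gather}
\end{definition}

These conditions involve only the limit flow. They assume nothing about the solution of \eqref{micro}.

\subsection{Key auxiliary lemmas}
The three lemmas below are proved in Section~\ref{sec:aux}. For a configuration $X$, define
\begin{gather*}
d_X=\min_{i\ne j}|X_i-X_j|,\qquad S=1+\max_i\frac1N\sum_{j\ne i}|X_i-X_j|^{1-d},\\
\err=\frac1N+RS+N^{3/2}R^dS^2,\qquad(\sG F)_i=\frac1N\sum_{j\ne i}G(X_i-X_j)F_j.
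\end{gather*}
Let $\sigma_i$ be the uniform probability measure on $\partial B_i$, and let $u_F=\frac1N\sum_j(G*\sigma_j)F_j$.

\begin{lemma}\label{lem:mob}
Suppose $d_X\ge8R$.
\begin{enumerate}[label=\textnormal{(\roman*).}]
\item For $F\in\cZ$ we have $\sA^{-1}F=\kappa^{-1}F+\Pi\sG F+\sE F$, where $\|\sE F\|_p\le C\err\|F\|_p$ for $p=2,\infty$.
\item If $0<r\le d_X/8$, then $\sA^{-1}\ge\kappa^{-1}-g(r)/N-C(\err+rS)$ as a quadratic form on $\cZ$.
\item If $F=\sA V$, then $\|\nabla(u^N-u_F)\|_{L^2}^2\le CNR^dS^2\|F\|_2^2$. Moreover, for every $i$,
\[
\Big|V_i-\kappa^{-1}F_i-(\sG F)_i-\int u^N\dd x\Big|\le C\big(\err+NR^{d/2}S\big)\|F\|_\infty.
\]
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:sample}
Let $z_1,\dots,z_N$ be independent, with laws whose average is $f_0$. Suppose that the two empirical averages in \eqref{Q} have variance at most $\mathsf v$ for all $t$ and $x$. There is $\Lambda=\Lambda(\kappa,T,f_0)$ such that, with probability at least $1-N^{-3}$, the configuration is $(\Lambda,\eps)$-regular with
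\[
\eps=C\Big(\sqrt{\mathsf v\log N}+\frac{k(\ell)\log N}N\Big).
\]
\end{lemma}

\begin{lemma}\label{lem:pair}
Let $z,z'\in\cK$, $D=|z-z'|>0$ and $\xi(t)=\bX(t,z)-\bX(t,z')$. Then $|\dot\xi|\le CD$ on $[0,T]$. If $r\le cD$, the set $\{t\in[0,T]:|\xi(t)|\le r\}$ is covered by at most $C$ intervals of length $Cr/D$.
\end{lemma}

\subsection{Statement of main results}
In the following theorems $\kappa>0$, $T>0$ and $f_0$ are arbitrary.

\begin{theorem}[Propagation of chaos in two dimensions]\label{thm:2D}
Let $d=2$, and let $z_1,\dots,z_N$ be independent with law $f_0$. For large $N$, with probability at least $1-N^{-2}$, the discs are initially disjoint, \eqref{micro} has a solution without contact on $[0,T]$, and
\[
\max_i\sup_{t\le T}|Z_i(t)-\bZ_i(t)|\le C\sqrt{\frac{\log N}N}.
\]
\end{theorem}

Here the paths $\bZ_i$ are independent and $\bZ_i(t)$ has law $f_t$, so this is propagation of chaos for whole trajectories.

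\begin{theorem}[Mean-field limit in three dimensions]\label{thm:3D}
Let $d=3$, fix $\Lambda$, and let $N$ be large. Suppose the initial configuration is $(\Lambda,N^{-0.53})$-regular and
\begin{equation}\label{sep}
|z_i-z_j|\ge N^{-0.4},\qquad\min_{t\le T}|\bX_i(t)-\bX_j(t)|\ge N^{-0.52}\qquad(i\ne j).
\end{equation}
Then \eqref{micro} has a solution without contact on $[0,T]$, and
\[
\max_i\sup_{t\le T}|Z_i(t)-\bZ_i(t)|\le CN^{-0.53}.
\]
\end{theorem}

\begin{theorem}[Existence of admissible configurations]\label{thm:exist}
Let $d=3$. There is $\Lambda$ such that, for every large $N$, some configuration satisfies the hypotheses of Theorem~\ref{thm:3D} and $\cW_1(\mu_0^N,f_0)\le CN^{-1/8}$.
\end{theorem}

\begin{corollary}[Derivation of the Vlasov--Stokes system]\label{cor:main}
The convergence
\begin{equation}\label{conv}
\lim_{N\to\infty}\ \sup_{t\le T}\Big(\cW_1(\mu_t^N,f_t)+\|u^N(t)-u(t)\|_{L^2}\Big)=0\qquad\text{for every }T>0
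\end{equation}
holds almost surely for $d=2$, when $z_1,z_2,\dots$ are independent with law $f_0$. For $d=3$ it holds for a suitable sequence of initial configurations.
\end{corollary}

\begin{table}[h]
\renewcommand{\arraystretch}{1.4}
\caption{The mean-field limit from \eqref{micro} to \eqref{VS}}\label{table}
\begin{tabular}{lcc}
\hline
&$d=2$&$d=3$\\ \hline
Radius&$e^{-4\pi N/\kappa}$&$\kappa/(6\pi N)$\\ \hline
Initial data&independent&regular and separated\\ \hline
Lower bound on $d_X$&$e^{-C\sqrt{N\log N}}$&$\frac12N^{-0.52}$\\ \hline
Error of each trajectory&$C\sqrt{\log N/N}$&$CN^{-0.53}$\\ \hline
\end{tabular}
\end{table}

Table~\ref{table} lists the bounds. The three-dimensional exponents are not optimized. The difference between the dimensions has a simple heuristic explanation. For independent data the expected number of near contacts is about $N^2R^{d-1}$, which tends to zero for $d=2$ and is of order one for $d=3$. Our method does not control the dynamics after a near contact.

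The results also hold for particles that rotate freely with zero torque. One enlarges $\cH$ to the fields that are rigid motions on each ball, with $V_i$ the value at the center. This only decreases the minimum in \eqref{proj} below, and the proofs are unchanged. Rotational inertia is not treated.

\section{Stability Estimates}\label{sec:stab}
In this section we fix a $(\Lambda,\eps)$-regular configuration with $\ell^2\log(1/\ell)\le\eps\le1$. Define
\[
a(t)=\sup_{s\le t}\|X(s)-\bX(s)\|_\infty,\qquad b(t)=\sup_{s\le t}\|V(s)-\bV(s)\|_\infty.
\]
The influence of nearby particles is measured by
\[
n_i=\frac1N\sum_{j\ne i}k(|X_i-X_j|)\one_{\{|X_i-X_j|\le2\ell\}},\qquad\nu=\|n\|_\infty+\err.
\]
We work on a time interval $[0,t_*]\subset[0,T]$ on which
\begin{equation}\label{boot}
a\le\ell,\qquad d_X\ge8R,\qquad\sA\le2\kappa,\qquad\nu\le\nu_0.
\end{equation}
Here $\nu_0>0$ is a small constant independent of $N$, fixed by the two absorption arguments below. Conditions \eqref{boot} are verified in Sections~\ref{sec:2D} and~\ref{sec:3D}.

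Since $a\le\ell$, the true positions satisfy \eqref{D} with $2^d\Lambda$ in place of $\Lambda$. Summing over dyadic shells and using $\beta<d$, we get
\begin{equation}\label{shell}
\sup_x\frac1N\sum_j\Big[(|x-\bX_j|+\ell)^{-\beta}+(|x-X_j|+\ell)^{-\beta}\Big]\le C.
\end{equation}

\subsection{A pointwise estimate for the resistance matrix}

\begin{lemma}\label{lem:point}
Under \eqref{boot}, for all $Y\in(\R^d)^N$ and all $i$,
\[
|(\sA Y)_i-\kappa Y_i|\le C\|Y\|_2+C\nu\|Y\|_\infty.
\]
\end{lemma}

\begin{proof}
Write $G=G_\ell+(G-G_\ell)$. The Cauchy--Schwarz inequality, \eqref{Gell} and \eqref{shell} give
\begin{equation}\label{Gsplit}
|(\sG F)_i|\le C\|F\|_2+Cn_i\|F\|_\infty\qquad\text{for all }F.
\end{equation}
Take $F=\sA Y\in\cZ$. Then $\|F\|_2\le2\kappa\|Y\|_2$, and Lemma~\ref{lem:mob}(i) gives $\Pi Y=\kappa^{-1}F+\Pi\sG F+\sE F$. Hence
\[
|F_i-\kappa Y_i|\le C\|Y\|_2+C\nu\|F\|_\infty.
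\]
For small $\nu_0$ this implies $\|F\|_\infty\le C\|Y\|_\infty$, and the claim follows.
\end{proof}

\subsection{The paired inequalities}

\begin{proposition}\label{prop:pair}
Let $\omega_i=n_i+\|n\|_2+\err+\nu^2$. Under \eqref{boot}, for $t\le t_*$,
\begin{equation}\label{paired}
\begin{cases}
a(t)\le\displaystyle\int_0^tb\dd s,\\[3mm]
b(t)\le C\displaystyle\int_0^t(a+\eps)\dd s+C\max_i\int_0^t\omega_i\dd s.
\end{cases}
\end{equation}
\end{proposition}

\begin{proof}
The first inequality is immediate. The velocity error $w=V-\bV$ satisfies
\begin{equation}\label{weq}
\dot w=-\sA w-q,\qquad w(0)=0,\qquad q:=\sA(X)\bV-\bF.
\end{equation}

We first estimate $q$. We claim that
\begin{equation}\label{cons}
|(G*J)(\bX_i)-(\sG\bF)_i|\le C(a+\eps+n_i).
\end{equation}
Indeed, $\bF$ and $J$ are bounded. Replacing $G$ by $G_\ell$ changes the first term by at most $C\ell^2\log(1/\ell)\le C\eps$ and the second by at most $Cn_i$. Since $a\le\ell$,
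\[
|G_\ell(X_i-X_j)-G_\ell(\bX_i-\bX_j)|\le Ca\,(|\bX_i-\bX_j|+\ell)^{-\beta}.
\]
By \eqref{shell}, replacing $X$ by $\bX$ therefore costs $Ca$. What remains is bounded by \eqref{Q} at $x=\bX_i$, because $G_\ell(0)=0$.

Now set
\[
Y_i=(G*J)(\bX_i)-(\sG\Pi\bF)_i-(\sE\Pi\bF)_i.
\]
By \eqref{Q} we have $\|\bF-\Pi\bF\|_\infty\le\eps$. So \eqref{Gsplit} and \eqref{cons} give $|Y_i|\le C(a+\eps+n_i+\err)$. The definition of $\bF$ reads
\begin{equation}\label{Vbar}
\bV_i=\kappa^{-1}\bF_i+(G*J)(\bX_i)+\int u\dd x.
\end{equation}
By Lemma~\ref{lem:mob}(i), $\bV-\sA^{-1}\Pi\bF$ differs from $Y$ by an element of the kernel of $\sA$. Thus $q=\sA Y+\Pi\bF-\bF$, and Lemma~\ref{lem:point} yields
\begin{equation}\label{qbound}
|q_i|+\|q\|_2\le C(a+\eps+\omega_i)\qquad\text{for every }i.
\end{equation}

Next we use monotonicity. Since $\langle w,\sA w\rangle\ge0$, equation \eqref{weq} gives
\[
\|w(t)\|_2\le\int_0^t\|q\|_2\dd s.
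\]
By Lemma~\ref{lem:point}, each particle satisfies $|\dot w_i+\kappa w_i|\le C\|w\|_2+C\nu_0b+|q_i|$. Duhamel's formula gives
\[
b(t)\le\frac C\kappa\Big(\int_0^t\|q\|_2\dd s+\nu_0b(t)\Big)+\max_i\int_0^t|q_i|\dd s.
\]
We absorb the term containing $\nu_0$ and apply \eqref{qbound}.
\end{proof}

\subsection{The fluid velocity}

\begin{lemma}\label{lem:fluid}
Suppose that \eqref{boot} holds on $[0,T]$, and that $a$, $b$, $\eps$, $\nu$ and $NR^{d/2}S$ tend to zero uniformly on $[0,T]$ as $N\to\infty$. Then $\sup_{t\le T}\|u^N-u\|_{L^2}\to0$.
\end{lemma}

\begin{proof}
All limits below are uniform in time. Let $F=\sA V$. By Lemma~\ref{lem:point} and \eqref{qbound},
\[
\|F-\bF\|_\infty=\|\sA w+q\|_\infty\to0.
\]
Compare Lemma~\ref{lem:mob}(iii) with \eqref{Vbar}, using \eqref{Gsplit} and \eqref{cons}. This shows that $\int(u^N-u)\dd x\to0$. Lemma~\ref{lem:mob}(iii) and Poincar\'e's inequality also give $u^N-\int u^N\dd x-u_F\to0$ in $L^2$.

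Finally, $G\in L^2$. Replacing $G*\sigma_j$ by $G_\ell(\cdot-\bX_j)$ and $F_j$ by $\bF_j$ therefore changes $u_F$ by $o(1)$ in $L^2$. By \eqref{Q}, $u_F\to G*J$ in $L^2$.
\end{proof}

\section{Propagation of Chaos in Two Dimensions}\label{sec:2D}
We now prove Theorem~\ref{thm:2D}. The accuracy of \eqref{paired} is far too low to exclude contact directly. It is, however, high enough to dominate the law of the particles by a product density up to a factor $e^{o(N)}$. Contact requires an exponentially close approach, so this loss is affordable.

\begin{proof}[Proof of Theorem~\ref{thm:2D}]
Since $G\in L^2$, Lemma~\ref{lem:sample} applies with $\mathsf v=C/N$. With probability at least $1-N^{-3}$, the configuration is $(\Lambda,\eps)$-regular with $\eps=C_0\sqrt{\log N/N}$, for some fixed $C_0\ge1$. Define
\[
\delta(t)=e^{\lambda t}\eps,\qquad L(t)=\Gamma N\delta(t),\qquad\Xi_i=\sum_{j\ne i}\log_+\frac1{N|X_i-X_j|}.
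\]
The numbers $\lambda,\Gamma\ge1$ are chosen below. The constants $C$ in this proof do not depend on them, although the lower threshold for $N$ does. On $[0,T]$ we have $\log^3N\ll L\ll N$ and $\delta\ll\ell$.

Suppose $\varphi\ge0$ is a function on $\T^2\times\R^2$ with mass at most $1+\vartheta$ and spatial marginal bounded by $C$. We have $\int_{|x|\le1/N}(N|x|)^{-3/2}\dd x=4\pi N^{-2}$. Integrating first in the variables $j\ne i$ gives
\begin{equation}\label{expmom}
\int e^{3\Xi_i/2}\varphi^{\otimes N}\dd Z\le(1+\vartheta+CN^{-2})^N.
\end{equation}
Let $\Omega$ be the event that the configuration is regular and $\max_i\Xi_i(0)\le L(0)-1$. By \eqref{expmom} with $\varphi=f_0$ and Markov's inequality, $\PP(\Omega)\ge1-2N^{-3}$.

On $\Omega$, let $\tau$ be the first time at which $a+b=\delta$ or $\max_i\Xi_i=L$. Set $\tau=T$ if there is no such time in $[0,T]$. Up to time $\tau$,
\begin{equation}\label{dmin2}
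d_X\ge N^{-1}e^{-L}\gg R,
\end{equation}
so the solution exists on $[0,\tau]$.

\medskip\noindent
\textbf{Step 1: the trajectories stay close.}
On $[0,\tau]$ we have $S\le1+Ne^L$, and hence $\err\le2/N$. Apply Lemma~\ref{lem:mob}(ii) with $r=N^{-2}e^{-L}$. Then $rS\le2/N$ and $g(r)\le L$, so $\sA^{-1}\ge\kappa^{-1}-CL/N$. It follows that
\begin{equation}\label{trace}
\sA\le\kappa+\frac{CL}N,\qquad\operatorname{tr}\sA\le2\kappa N+CL.
\end{equation}
Each particle has at most $C\log^2N$ others within distance $2\ell$. Therefore
\[
n_i\le\frac{C\log^3N+\Xi_i}N\le\frac{2L}N.
\]
Thus \eqref{boot} holds and $\omega_i\le C\Gamma\delta$. Proposition~\ref{prop:pair} gives
\begin{equation}\label{step1}
a(t)+b(t)\le C\Gamma\int_0^t\delta\dd s\le\frac{C_1\Gamma}\lambda\,\delta(t),\qquad t\le\tau.
\end{equation}

\medskip\noindent
\textbf{Step 2: a bound on the density.}
Fix $t<T$. The vector field in \eqref{ODE} has divergence $-\operatorname{tr}\sA$, and its flow is injective. By Liouville's formula, the law of $Z(t)$ restricted to $\Omega\cap\{t<\tau\}$ has density
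\[
\exp\Big(\int_0^t\operatorname{tr}\sA\dd s\Big)\prod_if_0(z_i)
\le e^{CL(t)/\lambda}\prod_if_t(\bZ_i(t))
\]
at the point $Z(t)$. We used \eqref{trace} and \eqref{transport}. Now $f_t$ is Lipschitz and $|Z_i(t)-\bZ_i(t)|\le\delta(t)$. So, for a fixed compact set $\cK'$,
\[
f_t(\bZ_i(t))\le\varphi_t(Z_i(t)),\qquad\varphi_t:=f_t+C\delta(t)\one_{\cK'}.
\]
Apply \eqref{expmom} with $\vartheta=C\delta(t)$, and recall that $N\delta=L/\Gamma$. Markov's inequality gives
\[
\PP\big(\Omega,\ t<\tau,\ \Xi_i(t)\ge L(t)-1\big)\le C\exp\Big[\Big(-\frac32+\frac{C_2}\lambda+\frac{C_2}\Gamma\Big)L(t)\Big].
\]
Choose $\Gamma=\max\{1,8C_2\}$ and then $\lambda=\max\{\Gamma,2C_1\Gamma\}$. We obtain
\begin{equation}\label{step2}
\PP\big(\Omega,\ t<\tau,\ \Xi_i(t)\ge L(t)-1\big)\le Ce^{-5L(t)/4}.
\end{equation}
By \eqref{step1}, we also have $a+b\le\delta/2$ on $[0,\tau]$. The first stopping condition is therefore never met.

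\medskip\noindent
\textbf{Step 3: no close encounter occurs.}
On $[0,\tau]$ the velocities are bounded. By \eqref{dmin2}, the Lipschitz function $\Xi_i-L$ has derivative at most $CN^2e^{L(t)}$ almost everywhere. Its initial value is at most $-1$. If it reaches $0$ at time $\tau$, then
\[
1\le CN^2\int_0^\tau e^{L(t)}\one_{\{\Xi_i(t)\ge L(t)-1\}}\dd t.
\]
Take expectations, use \eqref{step2} and sum over $i$:
\[
\PP\big(\Omega,\ \max_i\Xi_i(\tau)=L(\tau)\big)\le CN^3\int_0^Te^{-L(t)/4}\dd t\le N^{-3}.
\]
With probability at least $1-3N^{-3}$, we conclude that $\tau=T$ and $a(T)+b(T)\le e^{\lambda T}\eps$.
\end{proof}

\section{Mean-Field Limit in Three Dimensions}\label{sec:3D}
Throughout this section $r_N=N^{-0.52}$ and $\eps=N^{-0.53}$. These scales satisfy $\eps\ll r_N\ll N^{-1/2}$. The first relation lets the particles inherit the separation of the characteristics. The second leaves enough room to place $N$ separated trajectories.

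\subsection{Convergence of separated configurations}

\begin{proof}[Proof of Theorem~\ref{thm:3D}]
Let $[0,t_*]\subset[0,T]$ be the maximal interval on which $a\le r_N/4$. On this interval,
\[
|X_i-X_j|\ge\tfrac12|\bX_i-\bX_j|\ge\tfrac12r_N\gg R.
\]
Each particle has at most $C\log^3N$ others within distance $2\ell$. Together with \eqref{shell}, this gives
\begin{equation}\label{3Dinst}
S\le C+\frac{C\log^3N}{Nr_N^2}\le N^{0.05},\qquad\err\le CN^{-0.95},\qquad\|n\|_\infty\le CN^{-0.48}\log^3N.
\end{equation}
Lemma~\ref{lem:mob}(ii) with $r=4R$ gives $\sA^{-1}\ge\frac3{4\kappa}-o(1)$. Thus \eqref{boot} holds.

The bound on $\|n\|_\infty$ in \eqref{3Dinst} exceeds $r_N$, so we must use the short duration of close encounters. Fix $i$. For $j\ne i$ let
\[
\xi_j=\bX_i-\bX_j,\qquad D_j=|z_i-z_j|,\qquad\tau_j=\big|\{t\in[0,T]:|\xi_j(t)|\le4\ell\}\big|.
\]
Apply Lemma~\ref{lem:pair} at the dyadic scales between $r_N$ and $cD_j$, and use the trivial bound at larger distances. This gives
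\[
\int_0^T\frac{\dd t}{|\xi_j(t)|}\le\frac{C\log N}{D_j}.
\]
If $|\xi_j|\le3\ell$ at some time, then the bound $|\dot\xi_j|\le CD_j$ implies
\[
\tau_j\ge c\min\{1,\ell/D_j\}\ge cN^{-0.4}/D_j.
\]
Here we used that both $D_j$ and $\ell$ are at least $N^{-0.4}$. Only such indices $j$ contribute to $n_i$. By \eqref{D}, $\sum_j\tau_j\le C\log^3N$. Hence
\[
\int_0^{t_*}n_i\dd t\le\frac{C\log N}N\,N^{0.4}\sum_j\tau_j\le CN^{-0.6}\log^4N.
\]
The Cauchy--Schwarz inequality and \eqref{3Dinst} now yield
\[
\int_0^{t_*}\|n\|_2\dd t\le C\Big(\sup_{t\le t_*}\|n\|_\infty\cdot\frac1N\sum_i\int_0^{t_*}n_i\dd t\Big)^{1/2}\le CN^{-0.54}\log^4N.
\]
Consequently $\max_i\int_0^{t_*}\omega_i\dd t\le\eps$. Proposition~\ref{prop:pair} and Gr\"onwall's inequality give $a+b\le C\eps$ on $[0,t_*]$. Since $C\eps<r_N/4$ for large $N$, we have $t_*=T$.
\end{proof}

\subsection{Construction of the initial data}
We first draw a sample whose error in \eqref{Q} is smaller than $\eps$. We then move a small fraction of its points by $O(r_N)$ to separate the trajectories.

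\begin{proof}[Proof of Theorem~\ref{thm:exist}]
\textbf{Step 1: stratified sampling.}
Partition $\T^3\times\R^3$ into cubes $Q$ of side $h=1/\lceil N^{1/8}\rceil$. At most $CN^{3/4}$ of them have positive mass $f_0(Q)$. From each such cube draw $\lfloor Nf_0(Q)\rfloor$ points with law $f_0\one_Q/f_0(Q)$. The unused part of the density is
\[
f_{\rm rem}=f_0-\sum_Q\frac{\lfloor Nf_0(Q)\rfloor}{Nf_0(Q)}f_0\one_Q.
\]
It satisfies $0\le f_{\rm rem}\le f_0$ and has mass $\theta_0\le CN^{-1/4}$. Draw the remaining $N\theta_0$ points with law $f_{\rm rem}/\theta_0$. All draws are independent, and we call the points $y_1,\dots,y_N$. Their laws average to $f_0$, and their empirical measure is within $C(h+\theta_0)$ of $f_0$ in $\cW_1$.

Fix $t,x$ and put $\phi(z)=G_\ell(x-\bX(t,z))\bF(t,z)$. We estimate the variance of $\frac1N\sum_j\phi(y_j)$, using that $f_t$ has a bounded spatial density.

Suppose $|x-\bX(t,\cdot)|\ge h$ on $Q$. Then the values of this distance on $Q$ are comparable, and $\phi$ oscillates on $Q$ by at most $Ch|x-\bX|^{-2}$. These cubes contribute at most
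\[
\frac{Ch^2}N\int_{|x'|\ge h}|x'|^{-4}\dd x'\le\frac{Ch}N.
\]
On the other cubes $|x-\bX|\le Ch$. Bounding variances by second moments, we see that they contribute at most $\frac CN\int_{|x'|\le Ch}|x'|^{-2}\dd x'\le Ch/N$. For any $r>0$, the remaining points contribute at most
\[
\frac1N\int|\phi|^2f_{\rm rem}\dd z\le\frac CN(r+\theta_0r^{-2}).
\]
With $r=N^{-1/12}$, the total variance is at most $CN^{-13/12}$. The variance of $\frac1N\sum_j\bF(t,y_j)$ is at most $C(h^2+\theta_0)/N$, which is smaller. Since $13/24>0.53$, Lemma~\ref{lem:sample} shows that $(y_i)$ is $(\Lambda_0,\eps/2)$-regular with probability tending to one.

The expected number of pairs with $|y_i-y_j|\le2N^{-0.4}$ is at most $CN^2(N^{-0.4})^6\to0$. So with probability tending to one there is no such pair.

\medskip\noindent
\textbf{Step 2: counting encounters.}
Let $\eta=Mr_N$, where $M\ge1$ is a constant chosen in Step 3. Let $C_\Psi\ge1$ be a Lipschitz constant for all $\Psi_t$, $t\le T$. Call $i\ne j$ \emph{neighbors} if
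\[
\min_{t\le T}|\bX(t,y_i)-\bX(t,y_j)|\le3C_\Psi\eta.
\]
Fix $y_i$ and discretize time with mesh $\eta$. The set of values of $y_j$ satisfying this condition has $f_0$-measure at most $C\eta^{-1}\eta^3=C\eta^2$. Conditionally on $y_i$, the number of neighbors of $i$ is thus a sum of independent indicators with mean at most
\[
p_N=CN\eta^2=CM^2N^{-0.04}.
\]
It exceeds $100$ with probability at most $p_N^{100}$. Let $\cS$ be the set of indices that have a neighbor. By a union bound and Markov's inequality, with probability tending to one each index has at most $100$ neighbors and
\[
\#\cS\le\theta N,\qquad\theta:=N^{-0.039}.
\]
Fix a sample with all the properties found in Steps 1 and 2.

\medskip\noindent
\textbf{Step 3: separating the trajectories.}
Set $z_i=y_i$ for $i\notin\cS$. For $i\in\cS$ we choose $z_i\in B(y_i,\eta)\subset\cK$, one index after another. Any such choice satisfies the first condition in \eqref{sep}. It also satisfies the second for all pairs that are not neighbors.

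Suppose that a neighbor $j$ of $i$ has already been placed, and let $D=|y_i-z_j|\ge N^{-0.4}\gg\eta$. Call $z\in B(y_i,\eta)$ \emph{forbidden by $j$} if $|\bX(t,z)-\bX(t,z_j)|<r_N$ for some $t\le T$. At such a time,
\[
|\bX(t,y_i)-\bX(t,z_j)|\le2C_\Psi\eta.
\]
By Lemma~\ref{lem:pair}, $t$ lies in one of at most $C$ intervals of length $C\eta/D$, which do not depend on $z$. Cover these intervals by a grid of mesh $r_N/D$, with at most $CM$ points.

The relative speed of the trajectories starting at $z$ and $z_j$ is at most $CD$. So at some grid time $t'$,
\[
\Psi_{t'}(z)\in B\big(\bX(t',z_j),Cr_N\big)\times B\big(\bV(t',y_i),C\eta\big).
\]
The Jacobian of $\Psi_{t'}$ is bounded below. The set forbidden by $j$ therefore has volume at most $CMr_N^3\eta^3=CM^{-2}\eta^6$, with $C$ independent of $M$. If $M$ is large enough, $100$ such sets cannot cover $B(y_i,\eta)$. Hence every $z_i$ can be chosen, and \eqref{sep} holds.

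\medskip\noindent
\textbf{Step 4: regularity survives.}
Since $\eta\ll\ell$, the new configuration satisfies \eqref{D} with $\Lambda=8\Lambda_0$. By \eqref{Gell}, the first average in \eqref{Q} changes by at most
\[
\frac{C\eta}N\sum_{j\in\cS}\big(|x-\bX(t,y_j)|+\ell\big)^{-2}\le C\eta\,\theta^{1/3}\le CN^{-0.533}.
\]
To bound the sum, we used \eqref{D} at distances below $\theta^{1/3}$ and $\#\cS\le\theta N$ at larger distances. The second average changes by at most $C\eta\theta$. Both changes are $o(\eps)$, so the new configuration is $(\Lambda,\eps)$-regular. Finally,
\[
\cW_1(\mu_0^N,f_0)\le C(h+\theta_0+\eta)\le CN^{-1/8}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Since $f_t$ is the image of $f_0$ under the Lipschitz map $\Psi_t$,
\[
\cW_1(\mu_t^N,f_t)\le a(t)+b(t)+C\cW_1(\mu_0^N,f_0).
\]
The hypotheses of Lemma~\ref{lem:fluid} follow from Step 1 of Section~\ref{sec:2D} when $d=2$, and from \eqref{3Dinst} when $d=3$.

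For $d=2$, apply Theorem~\ref{thm:2D} and the Borel--Cantelli lemma for each integer $T$, together with the almost sure convergence of $\mu_0^N$ to $f_0$. For $d=3$, use the configurations of Theorem~\ref{thm:exist} for the horizon $T=m$. There is an increasing sequence $N_m$ such that the supremum in \eqref{conv}, with $T=m$, is at most $1/m$ for $N\ge N_m$. Take these configurations for $N_m\le N<N_{m+1}$.
\end{proof}

\section{Proof of Key Auxiliary Lemmas}\label{sec:aux}
It remains to prove the statements deferred from Section~\ref{sec:prelim}.

\subsection{Proof of Lemma~\ref{lem:mob}}
Let $\sigma^r$ be the uniform probability measure on the sphere of radius $r$ about the origin. Since $G_0$ is biharmonic away from the origin,
\[
G_0*\sigma^r=G_0+\frac{r^2}{2d}\Delta G_0\qquad\text{for }|x|>r.
\]
A direct computation shows that the right side equals $g(r)I$ on $|x|=r$. The left side is continuous and solves the homogeneous Stokes system inside the ball. Hence
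\begin{equation}\label{inside}
G_0*\sigma^r=g(r)I\qquad\text{for }|x|\le r.
\end{equation}

For $r\le d_X/8$, let $\sigma_i^r$ be the translate of $\sigma^r$ centered at $X_i$. Let $\sM^r$ be the symmetric matrix with blocks
\[
\sM_{ij}^r=\frac1N\iint G(x-y)\dd\sigma_i^r(x)\dd\sigma_j^r(y).
\]
It is nonnegative, because the Fourier coefficients of $G$ are. By \eqref{inside}, $\sM_{ii}^r=(g(r)I+O(1))/N$. For $i\ne j$, the block $\sM_{ij}^r$ differs from $G(X_i-X_j)/N$ by at most $Cr|X_i-X_j|^{1-d}/N$. The Schur test gives
\begin{equation}\label{Mr}
\Big\|\sM^r-\frac{g(r)}NI-\sG\Big\|_{p\to p}\le C\Big(\frac1N+rS\Big),\qquad p=2,\infty.
\end{equation}

Let $F\in\cZ$. If $\psi\in\cH$ takes the values $V_i$ on the balls, then $\int\nabla u_F:\nabla\psi\dd x=\langle F,V\rangle$. Also $\|\nabla u_F\|_{L^2}^2=\langle F,\sM^RF\rangle$. By \eqref{Adef},
\begin{equation}\label{proj}
\begin{aligned}
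\langle F,\sA^{-1}F\rangle
&=\max_V\big(2\langle F,V\rangle-\langle V,\sA V\rangle\big)
=\max_{\psi\in\cH}\int\big(2\nabla u_F:\nabla\psi-|\nabla\psi|^2\big)\dd x\\
&=\langle F,\sM^RF\rangle-\min_{\psi\in\cH}\|\nabla(\psi-u_F)\|_{L^2}^2.
\end{aligned}
\end{equation}
When $F=\sA V$, the minimum is attained at $u^N$.

We now bound this minimum. In $B(X_i,2R)$ write $u_F=\frac1N(G_0*\sigma_i)F_i+h_i$. The first term is constant on $B_i$ by \eqref{inside}. The field $h_i$ is smooth and divergence-free, and
\[
|\nabla h_i|\le m_i:=\frac CN\Big(|F_i|+\sum_{j\ne i}|X_i-X_j|^{1-d}|F_j|\Big).
\]
Multiply $h_i-h_i(X_i)$ by a cut-off equal to one on $B_i$ and supported in $B(X_i,2R)$. The divergence of the product is supported in the annulus, has mean zero and is bounded by $Cm_i$.

Bogovskii's theorem \cite[Section III.3]{Gal} states that every mean-zero $L^2$ function on a bounded Lipschitz domain is the divergence of an $H_0^1$ field whose gradient is bounded in $L^2$ by a constant times the function. The constant is invariant under dilations. Applying it in the annulus, we obtain a divergence-free $\psi_i\in H_0^1(B(X_i,2R))$ with
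\[
\psi_i=h_i-h_i(X_i)\ \text{ on }B_i,\qquad\|\nabla\psi_i\|_{L^2}^2\le CR^dm_i^2.
\]
The supports of these fields are disjoint, and $u_F-\sum_i\psi_i\in\cH$. By the Schur test, the minimum in \eqref{proj} is at most
\begin{equation}\label{dipole}
CR^d\sum_im_i^2\le CNR^dS^2\|F\|_2^2.
\end{equation}

Thus the symmetric operator $\Pi\sM^R-\sA^{-1}$ on $\cZ$ has norm at most $CNR^dS^2$ for $\|\cdot\|_2$. Since $\|Y\|_2\le\|Y\|_\infty\le\sqrt N\|Y\|_2$, its norm for $\|\cdot\|_\infty$ is at most $CN^{3/2}R^dS^2$. Together with \eqref{Mr} at $r=R$, this proves (i).

Since $\sM^r\ge0$, \eqref{Mr} gives $\sG\ge-g(r)/N-C(N^{-1}+rS)$. Combined with (i), this proves (ii).

The first claim of (iii) is \eqref{dipole}. For the second, let $\psi=u^N-u_F$, which has the same mean as $u^N$. Averaging over $\partial B_i$ gives $V_i=(\sM^RF)_i+\int\psi\dd\sigma_i$. For a unit vector $e$,
\[
e\cdot\Big(\int\psi\dd\sigma_i-\int\psi\dd x\Big)=\int\nabla\big((G*\sigma_i)e\big):\nabla\psi\dd x.
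\]
Moreover $\|\nabla((G*\sigma_i)e)\|_{L^2}^2=Ne\cdot\sM_{ii}^Re\le CN$. So the last display is at most $CNR^{d/2}S\|F\|_2$ in absolute value, and \eqref{Mr} completes the proof.\qed

\subsection{Proof of Lemma~\ref{lem:sample}}
Take a net of $[0,T]\times\T^d$ with mesh $N^{-3}$. It has at most $CN^{12}$ points. At a net point, and for a radius $r=2^m\ell\le2$ with $m\ge0$, the count in \eqref{D} is a sum of independent indicators. Its mean is at most $C_1Nr^d$, with $C_1\ge1$. By Chernoff's inequality, it exceeds $6C_1Nr^d$ with probability at most $2^{-Nr^d}\le2^{-\log^2N}$. A union bound gives \eqref{D} on the net with probability $1-o(N^{-3})$. The velocities are bounded, so \eqref{D} follows for all $t,x,r$ after increasing the constant.

The expectations of the two averages in \eqref{Q} are $G_\ell*J$ and $\int J\dd x=0$. Their summands are independent and bounded by $Ck(\ell)/N$. By Bernstein's inequality, the asserted bound fails at a given net point with probability at most $N^{-16}$, once its constant is large enough. The averages and their expectations are Lipschitz in $(t,x)$ with constant at most $C\ell^{-2}\le CN$. Passing from the net to all points therefore costs only $CN^{-2}$.\qed

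\subsection{Proof of Lemma~\ref{lem:pair}}
The flow is bi-Lipschitz and $u$ is Lipschitz. Hence, on $[0,T]$,
\[
2c_1D\le|\xi|+|\dot\xi|\le CD,\qquad|\ddot\xi|\le CD.
\]
Suppose $|\xi(t_0)|\le r\le cD$ with $c\le c_1$. Then $|\dot\xi(t_0)|\ge c_1D$. Lift $\xi$ to $\R^d$ so that $\xi(t_0)$ has minimal length. Since $D\le\operatorname{diam}\cK$, for small $c$ and a small fixed $\tau_0$ the lift stays in $B(0,1/2)$ when $|t-t_0|\le\tau_0$. After decreasing $\tau_0$, Taylor's formula gives
\[
|\xi(t)|\ge\tfrac12c_1D|t-t_0|-r\qquad\text{for }|t-t_0|\le\tau_0.
\]
So within any interval of length $\tau_0$, the set $\{|\xi|\le r\}$ has diameter at most $4r/(c_1D)$. Cover $[0,T]$ by such intervals.\qed

\subsection{Proof of Proposition~\ref{prop:WP}}
Put $\rho=\int f\dd v$ and $j=\int vf\dd v$. If $\rho$ is a bounded probability density, the form $\int(|\nabla u|^2+\kappa\rho|u|^2)\dd x$ is coercive on $H^1$. The Lax--Milgram theorem and Stokes regularity give a unique solution $u\in W^{2,6}\subset C^1$ of the fluid equation. On bounded sets it depends in a Lipschitz way on $(\rho,j)\in L^\infty$.

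Conversely, a field $u$ that is Lipschitz in $x$ determines $f[u]$ through \eqref{transport}. For fields in a fixed ball of $L^\infty_tW^{1,\infty}_x$ and for short times,
\[
\|f_t[u]-f_t[\tilde u]\|_{L^\infty}\le Ct\|u-\tilde u\|_{L^\infty_{t,x}}.
\]
The contraction principle in the uniform norm gives a unique local solution. The same estimates show that $f$, and then $u$, is Lipschitz in time. The solution continues as long as
\[
P(t)=1+\sup\{|v|:(x,v)\in\operatorname{supp}f_s,\ s\le t\}
\]
remains finite.

The kinetic energy decreases, because
\[
\frac{\mathrm d}{\mathrm dt}\,\frac12\iint|v|^2f=-\int|\nabla u|^2-\kappa\iint|v-u|^2f.
\]
The field $u$ minimizes the dissipation on the right among divergence-free fields. Comparison with the zero field gives $\iint|v-u|^2f\le C$. On $[0,T]$ we also have $\|f\|_{L^\infty}\le C$. Together with the energy bound, this gives $\|\rho\|_{L^{5/3}}\le C$ and $\|\rho\|_{L^\infty}\le CP^3$. H\"older's inequality and interpolation yield
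\[
\|J\|_{L^{8/5}}\le C\|\rho\|_{L^4}^{1/2}\le CP^{7/8}.
\]
Since $G\in L^{8/3}$ and $|\int\rho u\dd x|\le C$, it follows that $\|u\|_{L^\infty}\le CP^{7/8}$. Along characteristics, $P(t)\le P(0)+C\int_0^tP^{7/8}\dd s$. Hence $P$ is bounded on $[0,T]$.\qed

\begin{thebibliography}{99}

\bibitem{All}
G.~Allaire.
Homogenization of the Navier--Stokes equations in open sets perforated with tiny holes I.
{\em Arch. Rational Mech. Anal.}, 113:209--259, 1990.

\bibitem{CH}
K.~Carrapatoso and M.~Hillairet.
On the derivation of a Stokes--Brinkman problem from Stokes equations around a random array of moving spheres.
{\em Comm. Math. Phys.}, 373:265--325, 2020.

\bibitem{DGR}
L.~Desvillettes, F.~Golse, and V.~Ricci.
The mean-field limit for solid particles in a Navier--Stokes flow.
{\em J. Stat. Phys.}, 131:941--967, 2008.

\bibitem{DJ}
M.~Duerinckx and P.-E. Jabin.
A duality method for mean-field limits with singular interactions: the 2D Vlasov--Poisson equation and fluctuations.
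arXiv:2608.04104, 2026.

\bibitem{FW}
X.~Feng and Z.~Wang.
Modulated Gibbs measure and mean-field limit for 3D Vlasov--Poisson--Fokker--Planck equations.
arXiv:2609.08640, 2026.

\bibitem{FLR}
F.~Flandoli, M.~Leocata, and C.~Ricci.
The Vlasov--Navier--Stokes equations as a mean field limit.
{\em Discrete Contin. Dyn. Syst. Ser. B}, 24:3741--3753, 2019.

\bibitem{Gal}
G.~P. Galdi.
{\em An Introduction to the Mathematical Theory of the Navier--Stokes Equations: Steady-State Problems}.
Second edition, Springer, 2011.

\bibitem{Hab}
S.~Haber.
A modified Monte-Carlo quadrature.
{\em Math. Comp.}, 20:361--368, 1966.

\bibitem{Ham}
K.~Hamdache.
Global existence and large time behaviour of solutions for the Vlasov--Stokes equations.
{\em Japan J. Indust. Appl. Math.}, 15:51--74, 1998.

\bibitem{HJ}
M.~Hauray and P.-E. Jabin.
Particle approximation of Vlasov equations with singular forces: propagation of chaos.
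{\em Ann. Sci. \'Ec. Norm. Sup\'er.}, 48:891--940, 2015.

\bibitem{Hil}
M.~Hillairet.
On the homogenization of the Stokes problem in a perforated domain.
{\em Arch. Ration. Mech. Anal.}, 230:1179--1228, 2018.

\bibitem{Hof1}
R.~M. H\"ofer.
Sedimentation of inertialess particles in Stokes flows.
{\em Comm. Math. Phys.}, 360:55--101, 2018.

\bibitem{Hof2}
R.~M. H\"ofer.
The inertialess limit of particle sedimentation modeled by the Vlasov--Stokes equations.
{\em SIAM J. Math. Anal.}, 50:5446--5476, 2018.

\bibitem{HMS}
R.~M. H\"ofer, A.~Mecherbet, and R.~Schubert.
Derivation of the monokinetic Vlasov--Stokes equations.
arXiv preprint, 2025.

\bibitem{HS1}
R.~M. H\"ofer and R.~Schubert.
Sedimentation of particles with very small inertia I: convergence to the transport-Stokes equation.
arXiv preprint, 2023.

\bibitem{HS2}
R.~M. H\"ofer and R.~Schubert.
Sedimentation of particles with very small inertia II: derivation, Cauchy problem and hydrodynamic limit of the Vlasov--Stokes equation.
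arXiv preprint, 2023.

\bibitem{JP}
P.-E. Jabin and B.~Perthame.
Notes on mathematical problems on the dynamics of dispersed particles interacting through a fluid.
In {\em Modeling in Applied Sciences}, pages 111--147. Birkh\"auser, 2000.

\bibitem{JW}
P.-E. Jabin and Z.~Wang.
Mean field limit and propagation of chaos for Vlasov systems with bounded forces.
{\em J. Funct. Anal.}, 271:3588--3627, 2016.

\bibitem{LP}
D.~Lazarovici and P.~Pickl.
A mean field limit for the Vlasov--Poisson system.
{\em Arch. Ration. Mech. Anal.}, 225:1201--1231, 2017.

\bibitem{Mec}
A.~Mecherbet.
Sedimentation of particles in Stokes flow.
{\em Kinet. Relat. Models}, 12:995--1044, 2019.

\bibitem{NS}
V.~Nguyen and R.~Shvydkoy.
Propagation of chaos for the Cucker--Smale systems under heavy tail communication.
{\em Comm. Partial Differential Equations}, 47:1883--1906, 2022.

\bibitem{NST}
V.~Nguyen, R.~Shvydkoy, and C.~Tan.
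Mean-field limits of deterministic and stochastic flocking models with nonlinear velocity alignment.
arXiv preprint, December 2025.

\bibitem{RP}
J.~Rotne and S.~Prager.
Variational treatment of hydrodynamic interaction in polymers.
{\em J. Chem. Phys.}, 50:4831--4837, 1969.

\end{thebibliography}
\end{document}
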